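\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
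\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Ring structures on intersection cohomology]{Ring structures on the intersection cohomology of toric and Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Big algebras turn the intersection cohomology of the affine Schubert varieties $\mathrm{Gr}^\lambda$ into commutative rings, and Hausel has asked for such rings on other singular varieties. We solve the equivariant form of this problem for complete toric varieties: a commutative ring structure exists if and only if the variety has a small toric orbifold resolution, and every graded one degenerates to the cohomology of such a resolution. We then show that the problem has no solution for explicit Schubert varieties in $\mathrm{SL}_8/B$ and $\mathrm{Spin}_8/B$, and for all but an exponentially small proportion of the Schubert varieties of classical type. For these varieties no commutative algebra can play the role of the big algebra.
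\end{abstract}

\maketitle

\section{Introduction}

Let $V(\lambda)$ be an irreducible representation of a complex simple Lie algebra $\g$. The Feigin--Frenkel center produces a commutative subalgebra $\mc B^\lambda(\g)\subset(\End V(\lambda)\otimes S(\g))^\g$, the big algebra, whose fibers at regular elements act cyclically on $V(\lambda)$ \cite{FFR}. Hausel \cite[Theorems 2.1 and 3.1]{Ha1} identified $\mc B^\lambda(\g)$ with the equivariant intersection cohomology of the affine Schubert variety $\mathrm{Gr}^\lambda$ of the dual group. This makes that intersection cohomology a ring, although in general $IH^*(X)$ is only a module over $H^*(X)$. The ring structure has proved useful: Zveryk \cite{Zv} lifted Jantzen's twining formula to an isomorphism between big algebras.

It is natural to ask how general this phenomenon is. The question goes back to Goresky and MacPherson \cite{GM}, who found two small resolutions of one Schubert variety that induce different products. Hausel calls it ringification.

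\begin{problem}[\cite{Ha2}]\label{problem}
Given a complex variety $X$, find a graded $H^*(X)$-algebra structure on $IH^*(X)$.
\end{problem}

A small resolution gives a solution, as in \cite{ST} for certain toric varieties. Solutions that do not come from small resolutions are known for $\mathrm{Gr}^\lambda$, for hypertoric varieties \cite{BP} and for nilpotent cones \cite{MP}. For toric varieties, the absence of a known product is the obstacle to showing that the toric $g$-vector of a polytope is an M-sequence, see \cite[Section 1]{Br}. We are not aware of an earlier proof that Problem \ref{problem} is unsolvable for some variety.

Our first result settles the equivariant problem for toric varieties. A \emph{small toric orbifold resolution} of $X$ is a small proper birational toric morphism $\widetilde X\to X$ with $\widetilde X$ simplicial.

\begin{theorem}\label{t:toric}
For a complete toric variety $X$ with torus $T$ the following are equivalent:
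\begin{itemize}
\item[(i)] The $H_T^*(X)$-module $IH_T^*(X)$ admits a structure of commutative $H_T^*(X)$-algebra.
\item[(ii)] It admits a structure of graded commutative $H^*_T(X)$-algebra.
\item[(iii)] $X$ has a small toric orbifold resolution.
\end{itemize}
Moreover, every algebra as in {\rm(ii)} is generated by $IH^2_T(X)$ and has a Gr\"obner degeneration to $H_T^*(\widetilde X)$ for some small toric orbifold resolution $\widetilde X$.
\end{theorem}

Our second result concerns the Schubert varieties $X_w=\overline{BwB/B}$ of a simple group $G$, and needs no equivariance. For a set $J$ of simple reflections write $w=w^Jw_J$, where $w_J\in W_J$ and $w^J$ is minimal in its coset.

\begin{theorem}\label{t:schubert}
Suppose that for some $J$ one of the following holds:
\begin{itemize}
\item $J$ has type $A_7$ and $w_J=62845173\in S_8$;
\item $J$ has type $D_4$ and $w_J=s_1s_3s_4s_2s_1s_3s_4$, where $s_2$ is the central node.
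\end{itemize}
Then:
\begin{itemize}
\item[(i)] $IH^*(X_w)$ admits no structure of graded associative $H^*(X_w)$-algebra, commutative or not.
\item[(ii)] No commutative algebra of $H^*(X_w)$-linear endomorphisms of $IH^*(X_w)$, graded or not, has a cyclic vector.
\end{itemize}
If $G$ is classical of rank $n$, then {\rm(i)} and {\rm(ii)} hold for all $w$ outside a subset of $W$ of proportion at most $(1-1/8!)^{\lfloor n/8\rfloor}$.
\end{theorem}

Part (ii) says that the mechanism behind big algebras, a commutative algebra acting cyclically, is unavailable for almost every Schubert variety.

Both theorems follow from one statement about arbitrary fans, Theorem \ref{t:main}: if the divisor classes lift to commuting operators on intersection cohomology, then the fan has a small triangulation. It also contains the generalized lower bound theorem of Murai and Nevo \cite{MN}, in a form that allows nonsimplicial polytopes (Corollary \ref{c:glbt}). Their argument, which recovers a triangulation from a Cohen--Macaulay ring, is the closest precedent for ours. We also borrow the local cohomology technique for Gr\"obner degenerations of \cite{CV}, the linear equations for triangulations of \cite{DHSS}, and the classical apolarity bound for sums of powers \cite{IK}.

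Section 2 collects the background on fans. Section 3 contains the proof of Theorem \ref{t:main}. In Section 4 we deduce Theorem \ref{t:toric}, and in Section 5 we prove Theorem \ref{t:schubert}.

\section{Minimal extension sheaves and small triangulations}

All cohomology has complex coefficients. In Sections 2--4, degree $j$ stands for cohomological degree $2j$. We put $\Hilb M=\sum_j\dim M^j\,q^j$ and compare such series coefficientwise.

\subsection{Minimal extension sheaves}
Let $\Sigma$ be a fan of pointed cones, not necessarily rational, in a real vector space $V$. Fix a generator $v_\rho$ of each ray $\rho$. Let $A$ and $A_\tau$ be the rings of complex polynomial functions on $V$ and on $\spn\tau$.

The \emph{minimal extension sheaf} $\mc L$ consists of graded free $A_\tau$-modules $L_\tau$, $\tau\in\Sigma$, with compatible $A$-linear restriction maps to faces. For a subfan $\Lambda$, let $L(\Lambda)$ be the space of compatible families over $\Lambda$. One requires that $L_0=\C$ and that, for $\tau\ne0$, the map $L_\tau\to L(\partial\tau)$ is an isomorphism modulo $A_\tau^{>0}$. Let $K_\tau$ be the kernel of this map, and let $K_0=\C$. The space $L(\Sigma)^0$ is spanned by a section $1$.

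\begin{theorem}[\cite{BBFK}, \cite{BL}, \cite{Ka}; see also \cite{Br}]\label{t:mes}\
\begin{itemize}
\item[(i)] The restriction maps between sections over subfans are surjective. If $\tau$ is simplicial, then $L_\tau=A_\tau$.
\item[(ii)] Let $d=\dim\tau>0$ and let $g_\tau$ be the toric $g$-polynomial of a cross-section of $\tau$. Then $\deg g_\tau<d/2$ and
\[
\Hilb L_\tau=\frac{g_\tau(q)}{(1-q)^d},\qquad \Hilb K_\tau=\frac{q^dg_\tau(1/q)}{(1-q)^d}.
\]
\item[(iii)] Let $\Sigma$ be rational, with toric variety $X$ and torus $T$. Then $L_\tau=IH_T^*(U_\tau)$ for the affine chart $U_\tau$, and the stalks of the intersection complex along the orbit of $\tau$ have Poincar\'e polynomial $g_\tau$. If $\Sigma$ is complete, then $L(\Sigma)=IH_T^*(X)$.
\end{itemize}
\end{theorem}

It follows from (ii) that, for $\tau\ne0$,
\begin{equation}\label{e:vanish}
K_\tau^j=0\ \text{ for } j\le \tfrac12\dim\tau,\qquad
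\Hom_A^j(L_\tau,K_\tau)=0\ \text{ for } j<\dim\tau-2\deg g_\tau.
\end{equation}
By the first statement, a section of degree $1$ is determined by its restrictions to the rays. So $L(\Sigma)^1$ has a basis $(\phi_\rho)$, where $\phi_\rho$ takes the value $1$ at $v_\rho$ and vanishes on the other rays. By the second statement and induction on cones, the graded algebra $\End\mc L$ of $A$-linear endomorphisms of the sheaf is $\C\oplus\End^{>0}\mc L$.

\subsection{Small triangulations}
A \emph{triangulation} of $\Sigma$ is a simplicial complex $\Gamma$ on the set of rays of $\Sigma$ whose faces are linearly independent and span the cones of a subdivision of $\Sigma$. A set of rays of $\tau$ is \emph{interior} to $\tau$ if it lies in no proper face of $\tau$.

\begin{definition}
A triangulation is \emph{small} if each of its faces that is interior to a cone $\tau\ne0$ has more than $\frac12\dim\tau$ elements.
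\end{definition}

These are the shallow triangulations of Bayer \cite{Ba}. For a simplicial subdivision of a rational fan, the fibers of the corresponding toric morphism over the orbit of $\tau$ have dimension $\max(\dim\tau-\dim\kappa)$, where $\kappa$ runs over the new cones meeting the relative interior of $\tau$. Hence a small morphism creates no new rays, and small triangulations are the same thing as small toric orbifold resolutions.

For a set $F$ of rays, write $x^F=\prod_{\rho\in F}x_\rho$. We denote the Stanley--Reisner ideal and ring of a complex $\Gamma$ by $I(\Gamma)$ and $\C[\Gamma]$.

\subsection{Commuting lifts}
\begin{definition}
A \emph{commuting lift} for $\Sigma$ is a subspace $C\subset\End^1\mc L$ of pairwise commuting operators with $C\cdot1=L(\Sigma)^1$.
\end{definition}

\begin{lemma}\label{l:cyclic}
Let $E=\C\oplus E^{>0}$ be a graded algebra and $M=\C1\oplus M^{>0}$ a graded $E$-module. If a commutative subalgebra $R\subset E$, not necessarily graded, has a cyclic vector in $M$, then there is a subspace $C\subset E^1$ of pairwise commuting elements with $C\cdot 1=M^1$.
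\end{lemma}
\begin{proof}
We have $R=\C\oplus R^+$ with $R^+=R\cap E^{>0}$. A cyclic vector $e$ has a nonzero component of degree $0$, so $R^+e=M^{>0}$. Take for $C$ the space of degree $1$ components of the elements of $R^+$.
\end{proof}

Let $C$ be a commuting lift. We may add the central operators $A^1$ to $C$. Choose a linear right inverse $a\mapsto m_a$ of $C\to L(\Sigma)^1$ with $m_{\ell\cdot1}=\ell$ for $\ell\in A^1$. Then $\mc L$ becomes a sheaf of modules over
\[
S=\C[x_\rho:\rho\text{ a ray of }\Sigma],
\]
with $x_\rho$ acting by $m_{\phi_\rho}$. A linear form $\ell$ acts as $\sum_\rho\ell(v_\rho)x_\rho$.

\section{From commuting operators to triangulations}

\begin{theorem}\label{t:main}
Suppose that $\Sigma$ has a commuting lift. Then $L(\Sigma)=S\cdot1$. For every monomial order, the initial ideal of the annihilator of $1$ is $I(\Gamma)$ for a small triangulation $\Gamma$ of $\Sigma$.
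\end{theorem}

Fix a monomial order. Let $S_\tau\subset S$ be generated by the variables of the rays of $\tau$, and let $J_\tau\subset S_\tau$ be the annihilator of $1\in L_\tau$. We prove the following by induction on $\dim\tau$.
\begin{itemize}
\item[(a)] The variables outside $S_\tau$ act on $L_\tau$ by zero, and $L_\tau=S_\tau/J_\tau$.
\item[(b)] $J_{\tau'}\subset J_\tau$ for each face $\tau'$ of $\tau$.
\item[(c)] $\ini J_\tau=I(\Gamma_\tau)$ for a small triangulation $\Gamma_\tau$ of $\tau$.
\end{itemize}
If $\dim\tau\le2$, then $L_\tau=A_\tau$, $J_\tau=0$, and there is nothing to prove.

\subsection{Gluing}
Let $\Lambda$ be a subfan whose cones satisfy (a)--(c). By (a), the projection $S_\tau\to S_{\tau'}$ that kills the extra variables sends $J_\tau$ into $J_{\tau'}$. Together with (b) this gives $(\ini J_\tau)\cap S_{\tau'}=\ini J_{\tau'}$. So the $\Gamma_\tau$ glue to a small triangulation $\Gamma_\Lambda$ of $\Lambda$.

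\begin{lemma}\label{l:glue}
We have $L(\Lambda)=S\cdot 1$, and the annihilator $J_\Lambda$ of $1\in L(\Lambda)$ satisfies $\ini J_\Lambda=I(\Gamma_\Lambda)$.
\end{lemma}
\begin{proof}
Suppose that the leading monomial of $f\in J_\Lambda$ is supported on a face of $\Gamma_\tau$. The projection of $f$ to $S_\tau$ lies in $J_\tau$ and has the same leading monomial, contrary to (c). Thus $\ini J_\Lambda\subset I(\Gamma_\Lambda)$, and
\[
\Hilb\C[\Gamma_\Lambda]\le\Hilb S/J_\Lambda\le\Hilb L(\Lambda).
\]
Each outer term is a sum over $\tau\in\Lambda$ of a series depending only on $\tau$. On the left this series counts the monomials whose support is a face interior to $\tau$. On the right it is $\Hilb K_\tau$, by Theorem \ref{t:mes}(i). By (a) and (c), the two sums agree over the faces of any one cone. Hence they agree term by term, and both inequalities are equalities.
\end{proof}

The lemma with $\Lambda=\Sigma$ reduces Theorem \ref{t:main} to (a)--(c). For the rest of the section, $\sigma$ is a cone of dimension $d\ge3$ whose proper faces satisfy (a)--(c).

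\begin{lemma}
The cone $\sigma$ satisfies {\rm(a)} and {\rm(b)}.
\end{lemma}
\begin{proof}
The $A$-submodule $S\cdot1\subset L_\sigma$ surjects onto $L(\partial\sigma)$ by Lemma \ref{l:glue}. So it equals $L_\sigma$, by Nakayama's lemma. A variable outside $S_\sigma$ kills $1$, hence kills $L_\sigma$. This proves (a).

Let $\tau\ne0$ be a proper face. The ring $S_\tau/J_\tau$ is free over $A_\tau$ with generators of degree at most $\deg g_\tau$, so its Castelnuovo--Mumford regularity is $\deg g_\tau$. Therefore $J_\tau$ is generated in degrees at most
\[
\deg g_\tau+1\le(\dim\tau+1)/2\le d/2.
\]
Let $f$ be such a generator and $\tau'$ any proper face of $\sigma$. On $L_{\tau'}$, the element $f$ acts through its projection to $S_{\tau\cap\tau'}$, which lies in $J_{\tau\cap\tau'}\subset J_{\tau'}$. So $f\cdot1\in K_\sigma$, and $f\cdot1=0$ by \eqref{e:vanish}.
\end{proof}

\subsection{The initial complex}
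From now on we write $S=S_\sigma$, $V=\spn\sigma$, $A=A_\sigma\subset S$, $J=J_\sigma$ and $g=g_\sigma$, and ``interior'' means interior to $\sigma$. Let $J_\partial\subset S$ be the annihilator of $1\in L(\partial\sigma)$. Then $\ini J_\partial=I(\Gamma_\partial)$, where $\Gamma_\partial=\Gamma_{\partial\sigma}$ is a simplicial sphere of dimension $d-2$. We have $J\subset J_\partial$, with equality in degrees $\le d/2$ by \eqref{e:vanish}. Define a complex $\Delta\supset\Gamma_\partial$ by
\[
I(\Delta)=\sqrt{\ini J}.
\]

\begin{lemma}\label{l:delta}
A face of $\Delta$ either belongs to $\Gamma_\partial$, or is interior and has more than $d/2$ elements. All faces of $\Delta$ are linearly independent.
\end{lemma}
\begin{proof}
Let $F\in\Delta$, so that $x^F\notin\ini J$. If $F$ lies in a proper face $\tau$, then $x^F\notin\ini J_\tau$ by (b), and $F\in\Gamma_\tau$. Otherwise $x^F\in\ini J_\partial$, which forces $|F|>d/2$. Also $|F|\le\dim S/J=d$.

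Since $\sigma$ is pointed, a linear dependence in $F$ has the form $\sum_{F_1}a_\rho v_\rho=\sum_{F_2}a_\rho v_\rho$, with $a_\rho>0$ and $F_1,F_2\subset F$ disjoint and nonempty. A face of $\sigma$ that contains one $F_i$ contains the other. So either $F_1\cup F_2\in\Gamma_\partial$, or both sets are interior and $|F|>d$. Neither is possible.
\end{proof}

\begin{lemma}\label{l:bound}
The fundamental cycle of $\Gamma_\partial$ is a boundary in $\Delta$.
\end{lemma}
\begin{proof}
Choose an integral weight on the variables that defines both $\ini J$ and $\ini J_\partial$. Homogenizing with a variable $s$ of degree $0$ gives a surjection $\mc R\to\mc R_\partial$ of graded quotients of $S[s]$, flat over $\C[s]$, with
\[
\mc R/s=S/\ini J,\qquad \mc R_\partial/s=\C[\Gamma_\partial],\qquad \mc R[s^{-1}]\simeq L_\sigma[s^{\pm1}].
\]
Let $h^i(-)$ denote the degree $0$ part of the $i$-th local cohomology with respect to the ideal $(x_\rho)$. The $\C[s]$-modules $h^i(\mc R)$ are finitely generated.

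The ring $L_\sigma$ is Cohen--Macaulay of dimension $d$, so $h^{d-1}(\mc R)$ is $s$-power torsion. The ring $\C[\Gamma_\partial]$ is Cohen--Macaulay of dimension $d-1$, so $h^{d-2}(\mc R_\partial/s)=0$ and $s$ is injective on $h^{d-1}(\mc R_\partial)$. Hence the map $h^{d-1}(\mc R)\to h^{d-1}(\mc R_\partial)$ vanishes.

Choose $e$ such that $s^e$ kills the $s$-power torsion of $h^d(\mc R)$. Let $\delta_k\colon h^{d-1}(\mc R/s^k)\to h^d(\mc R)$ be the connecting map; its image is killed by $s^k$. If $y\in h^{d-1}(\mc R/s^{e+1})$ has image $\bar y\in h^{d-1}(\mc R/s)$, then $\delta_1\bar y=s^e\delta_{e+1}y=0$. So $\bar y$ comes from $h^{d-1}(\mc R)$. It follows that
\begin{equation}\label{e:zero}
h^{d-1}(\mc R/s^{e+1})\longrightarrow h^{d-1}(\C[\Gamma_\partial])\quad\text{is zero.}
\end{equation}

Local cohomology is computed by the \v Cech complex $\bigoplus_F(-)[1/x^F]$. For $F\notin\Delta$, the element $x^F$ is nilpotent in $\mc R/s^{e+1}$, and the corresponding summand vanishes. Sending the cochain dual to $F\in\Delta$ to the element $1$ of the $F$-th summand is therefore a map of complexes. It induces a map $\widetilde H^{d-2}(\Delta)\to h^{d-1}(\mc R/s^{e+1})$. The same construction for $\C[\Gamma_\partial]$ identifies the cochains of $\Gamma_\partial$ with the part of multidegree $0$ of the \v Cech complex, so it is injective on cohomology. By \eqref{e:zero}, the restriction $\widetilde H^{d-2}(\Delta)\to\widetilde H^{d-2}(\Gamma_\partial)$ is zero. The lemma is the dual statement.
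\end{proof}

Fix a determinant on $V$. A \emph{wall} is a face of $\Delta$ with $d-1$ elements. Order the elements of each wall $W$ and, if $W\in\Gamma_\partial$, choose the order so that $\det(W,\cdot)\ge0$ on $\sigma$. Lemma \ref{l:bound} gives real numbers $c_B$, indexed by the faces $B\in\Delta$ with $d$ elements, such that for each wall $W$
\begin{equation}\label{e:wall}
\sum_{B=W\cup\{\rho\}}c_B\,\sgn\det(W,v_\rho)=
\begin{cases}1,&W\in\Gamma_\partial,\\0,&W\text{ interior.}\end{cases}
\end{equation}
Choose a solution with minimal support. Let $\Gamma$ be the complex generated by the $B$ with $c_B\ne0$, which we call its \emph{cells}. Then $\Gamma_\partial\subset\Gamma\subset\Delta$.

A vector of $V$ is \emph{generic} if it lies on no hyperplane spanned by rays of $\sigma$. Fix a generic $\xi\in\sigma$.

\begin{lemma}\label{l:initial}
We have $\ini J=I(\Gamma)$.
\end{lemma}
\begin{proof}
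The ring $\C[\Gamma]$ is a quotient of $S/\ini J$, so it suffices to prove that $\Hilb\C[\Gamma]\ge g(q)/(1-q)^d$.

Let $\Theta\subset A^1$ consist of the forms vanishing at $\xi$, and choose $t\in A^1$ with $t(\xi)=1$. The complex $\Gamma_\partial$ projects to a complete simplicial fan in $V/\R\xi$. Hence $\Theta$ is a regular sequence on $\C[\Gamma_\partial]$, and $M=\C[\Gamma_\partial]/(\Theta)$ is a Poincar\'e duality algebra of top degree $d-1$. Its integral is given on walls by $\int x^W=1/\det(W,\xi)$. By Lemma \ref{l:glue} and Theorem \ref{t:mes}(ii),
\[
\Hilb M=\frac{g(q)-q^dg(1/q)}{1-q}.
\]
Writing $g=\sum g_iq^i$, we get $\dim M^j=g_0+\dots+g_j$ for $j\le\deg g$.

For a cell $B$, let $z_B$ be the point of $\operatorname{Spec}S$ whose coordinates are those of $\xi$ in the basis $B$, extended by zero. We claim that
\begin{equation}\label{e:apolar}
\int f=\sum_B\frac{c_B\,f(z_B)}{|\det B|\;x^B(z_B)}\qquad\text{for } f\in S^{d-1}.
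\end{equation}
Both sides factor through $\C[\Gamma]/(\Theta)$. In degree $d-1$ this ring is spanned by the $x^W$ with $W$ a wall of $\Gamma$. Indeed, if $F\in\Gamma$ and $|F|<d$, then $F\cup\{\xi\}$ is independent. So modulo $\Theta$ a repeated variable in a monomial with support $F$ is a combination of variables outside $F$, and substituting it enlarges the support. For $B=W\cup\{\rho\}$, Cramer's rule gives $x_\rho(z_B)=\det(W,\xi)/\det(W,v_\rho)$. Thus \eqref{e:apolar} for $f=x^W$ is equation \eqref{e:wall}, and the claim follows.

Let $E$ be the homogeneous coordinate ring of the union of the lines $\C z_B$. By \eqref{e:apolar} and Poincar\'e duality, a form vanishing at all $z_B$ is zero in $M$. Hence $\dim E^j\ge\dim M^j$. Moreover, $E$ is free over $\C[t]$, so $\dim E^j$ is nondecreasing in $j$. Therefore $\Hilb E\ge g(q)/(1-q)$.

Lift a homogeneous $\C[t]$-basis $(e_i)$ of $E$ to $\C[\Gamma]$. The coordinate subspace of a cell $B$ is identified with $V\otimes\C$, so the restrictions $e_i|_B$ form a square matrix over $A$. Its value at $\xi$ is the invertible matrix $(e_i(z_B))$. So the $e_i$ are linearly independent over $A$, and
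\[
\Hilb\C[\Gamma]\ge\frac{\Hilb E}{(1-q)^{d-1}}\ge\frac{g(q)}{(1-q)^d}.\qedhere
\]
\end{proof}

\subsection{The initial complex is a triangulation}
Let $f_i$ be the number of faces of $\Gamma$ with $i$ elements, and let $f_i^\circ$ be the number of interior ones. Put $u=q/(1-q)$. By Lemmas \ref{l:glue} and \ref{l:initial},
\begin{equation}\label{e:f}
\sum_i f_iu^i=\frac{g(q)}{(1-q)^d},\qquad\sum_i f_i^\circ u^i=\frac{q^dg(1/q)}{(1-q)^d}.
\end{equation}
In particular, $\Gamma$ has $f_d=g(1)$ cells.

\begin{lemma}\label{l:pm}
We have $c_B=\pm1$ for every cell $B$.
\end{lemma}
\begin{proof}
The substitution $q\mapsto1/q$ sends $u$ to $-1-u$. So \eqref{e:f} gives $\sum f_i^\circ u^i=(-1)^d\sum f_i(-1-u)^i$, and the coefficient of $u^{d-1}$ yields
\[
df_d=f_{d-1}+f_{d-1}^\circ.
\]
By \eqref{e:wall}, an interior wall of $\Gamma$ lies in at least two cells, and a wall of $\Gamma_\partial$ lies in at least one. The last identity shows that these bounds are attained. Hence $|c_B|$ does not change across an interior wall, and it equals $1$ if $B$ has a wall in $\Gamma_\partial$. Each class of cells connected through walls has a wall in $\Gamma_\partial$, since otherwise we could delete it from the support of $c$.
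\end{proof}

For $F\in\Gamma$ and generic $\eta\in V$, put $\sigma_F=\sigma+\spn F$ and
\[
D_F(\eta)=\sum_{B\supset F,\ \eta\in\cone B+\spn F}c_B.
\]

\begin{lemma}\label{l:degree}
If $F$ is interior, then $D_F$ is constant. If $F\in\Gamma_\partial$, then $D_F$ is the indicator function of $\sigma_F$.
\end{lemma}
\begin{proof}
Let $\eta$ cross a hyperplane at a general point $p$ of it. Then $D_F$ jumps by a signed sum of the left-hand sides of \eqref{e:wall}, taken over the walls $W\supset F$ with $p\in\cone W+\spn F$. Only walls in $\Gamma_\partial$ contribute, which settles the first case.

In the second case, $D_F$ vanishes outside $\sigma_F$. It is constant inside $\sigma_F$, because $\cone W+\spn F\subset\partial\sigma_F$ for $F\subset W\in\Gamma_\partial$. To find the constant, fix such a wall $W$ and enter $\sigma_F$ at a general point $p\in\cone W$. If a wall $W'\in\Gamma_\partial$ contributes, then $p+y\in\cone W'$ for some $y\in\cone F$. Since $p+y$ is in the relative interior of $\cone W$, we get $W'=W$. So the jump is $1$.
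\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:main}]
Let $n_B(\eta)$ be the number of negative coordinates of $\eta$ in the basis $B$. By the binomial theorem,
\[
P_\eta(q):=\sum_Bc_Bq^{n_B(\eta)}=\sum_{F\in\Gamma}D_F(\eta)\,q^{|F|}(1-q)^{d-|F|}.
\]
For $F\in\Gamma_\partial$ we have $D_F(\xi)=1$ and $D_F(-\xi)=0$. All other faces have $|F|>d/2$. Using \eqref{e:f}, we find that $P_\xi\equiv g$ and $P_{-\xi}\equiv0$ modulo terms of degree $>d/2$. But $P_{-\xi}(q)=q^dP_\xi(1/q)$, so $\deg P_\xi<d/2$, and hence $P_\xi=g$. At $q=1$ this reads $\sum c_B=f_d$. By Lemma \ref{l:pm}, all $c_B$ equal $1$.

Now $D_\varnothing=1$ on $\sigma$, so each generic point of $\sigma$ lies in the cone of exactly one cell. In particular, these cones cover $\sigma$. Let $y$ be in the relative interior of $\cone F$, where $F\in\Gamma$, and let $\eta\in\sigma$ be generic and close to $y$. By Lemma \ref{l:degree}, $D_F(\eta)>0$. So $\eta\in\cone B+\spn F$ for some cell $B\supset F$, and $\eta\in\cone B$ because $\eta$ is close to $y$. If $y$ also lies in the relative interior of $\cone F'$ with $F'\in\Gamma$, the same argument and the uniqueness of $B$ give $F'\subset B$. Thus $F'=F$.

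We conclude that $\Gamma$ is a triangulation of $\sigma$. It is small by Lemma \ref{l:delta}, and Lemma \ref{l:initial} gives (c).
\end{proof}

\section{Toric varieties and polytopes}

\begin{proof}[Proof of Theorem \ref{t:toric}]
If $\widetilde X\to X$ is a small toric orbifold resolution, then $IH_T^*(X)=H_T^*(\widetilde X)$. So (iii) implies (ii), which implies (i).

Let $\Sigma$ be the fan of $X$. We first show that each $H_T^*(X)$-linear endomorphism of $L(\Sigma)=IH_T^*(X)$ comes from $\End\mc L$. It suffices to check that it preserves the kernels $Z_\tau$ of the surjections $L(\Sigma)\to L_\tau$.

Let $\sigma$ be a maximal cone. By the localization theorem, some class in $H_T^*(X)$ is nonzero at the fixed point of $\sigma$ and vanishes at the other fixed points. Since $L(\Sigma)$ embeds into the sum of the free modules $L_{\sigma'}$ over maximal cones $\sigma'$, the kernel of this class is $Z_\sigma$. So $Z_\sigma$ is preserved.

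Next, $Z_{\tau\cap\tau'}=Z_\tau+Z_{\tau'}$. Indeed, given $a\in Z_{\tau\cap\tau'}$, Theorem \ref{t:mes}(i) provides a global section equal to $0$ on $\tau$ and to $a$ on $\tau'$. Every cone of a complete fan is an intersection of maximal cones, so all $Z_\tau$ are preserved.

Assume (i). The multiplication operators form a commutative subalgebra of $\End\mc L$, and the unit is a cyclic vector. Lemma \ref{l:cyclic} gives a commuting lift, and Theorem \ref{t:main} gives (iii).

For a graded algebra we may rescale so that the unit is $1$, and let $m_a$ be multiplication by $a$. Theorem \ref{t:main} then presents the algebra as a quotient of $S$ that degenerates to $\C[\Gamma]=H_T^*(\widetilde X)$.
\end{proof}

Commuting lifts exist automatically when the $g$-polynomials have low degree.

\begin{corollary}\label{c:glbt}
Let $P$ be a polytope such that $g_{\lfloor\dim Q/2\rfloor}(Q)=0$ for every face $Q$ of dimension at least $2$, including $P$. Then $P$ has a triangulation without new vertices in which every simplex interior to a face $Q$ has dimension at least $\dim Q-\deg g(Q)$.
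\end{corollary}
\begin{proof}
Let $\Sigma$ be the fan of faces of the cone over $P$. By \eqref{e:vanish}, the hypothesis gives $\Hom_A^j(L_\tau,K_\tau)=0$ for $j\le2$ and $\dim\tau\ge3$.

For $a\in L(\Sigma)^1$, let $m_a$ be multiplication by $a$ on the cones of dimension at most $2$. If $m_a$ is defined on $\partial\tau$, it lifts to the free module $L_\tau$. The lift is unique, so it is linear in $a$, and $m_a1=a$ because $K_\tau^1=0$. The commutators of the lifts lie in $\Hom_A^2(L_\tau,K_\tau)=0$.

So Theorem \ref{t:main} applies. By \eqref{e:f}, the faces interior to $\tau$ have at least $\dim\tau-\deg g_\tau$ elements.
\end{proof}

\begin{remark}
For simplicial $P$ this is the theorem of Murai and Nevo \cite{MN}. An earlier extension, to polytopes with simplicial low-dimensional skeleton, is given in \cite{ABN}.
\end{remark}

\section{Schubert varieties}

From now on all degrees are cohomological. For an irreducible variety $Y$ of dimension $n$, normalize $IC$ to be the constant sheaf in degree $0$ on the smooth locus. By Verdier duality,
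\[
\mc E^k(Y):=\Hom(IC,IC[k])=\Hom(IC\otimes IC,\omega_Y[k-2n]).
\]
Exchanging the two factors defines an anti-involution $\dagger$ of the algebra $\mc E^{\mathrm{even}}(Y)$. It commutes with restriction to open subsets. For complete $Y$ it induces the adjoint with respect to the Poincar\'e pairing. The equivariant version $\mc E^*_T(Y)$ carries an $H^*(BT)$-linear anti-involution defined in the same way.

\begin{theorem}[\cite{So}, \cite{Gi}]\label{t:ext}
For a Schubert variety $X\subset G/B$, the natural map
\[
\mc E^*(X)\to\End_{H^*(X)}IH^*(X)
\]
is an isomorphism.
\end{theorem}

Recall also that $IH^*(X)$ is concentrated in even degrees, and that $\mc E^*(X)=\C\oplus\mc E^{>0}(X)$ because $IC$ is a shift of a simple perverse sheaf.

\subsection{Recovering the torus action}
Theorem \ref{t:main} needs equivariant operators, and Theorem \ref{t:ext} supplies only nonequivariant ones. The next proposition bridges the gap.

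Let $N$ be the affine toric variety of a cone $\sigma$ of full dimension, with torus $T$. We call $N$ \emph{thin} if, along each orbit of odd codimension $c$, the sheaf $\mc H^{c-1}(IC)$ has rank at most $1$.

\begin{proposition}\label{p:lift}
Let $N$ be thin.
\begin{itemize}
\item[(i)] The involution $\dagger$ is the identity on $\mc E^2(N)$.
\item[(ii)] If there is a subspace $C\subset\mc E^2(N)$ of pairwise commuting elements with $C\cdot1=IH^2(N)$, then $\sigma$ has a small triangulation.
\end{itemize}
\end{proposition}
\begin{proof}
On the smooth locus we have $\mc E^k=H^k(N^{\mathrm{sm}})$, and $\dagger$ is trivial on $\mc E^2$. The rays of $\sigma$ span $V$, so $\pi_1(N^{\mathrm{sm}})$ is finite and $H^1(N^{\mathrm{sm}})=0$.

Add the singular orbits one at a time, keeping the union open. If $U=U'\sqcup O$, where $i\colon O\to U$ is a closed orbit of codimension $c$, there is an exact sequence
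\[
\Hom(i^*IC\otimes i^*IC,\ \C_O[k-2c])\to\mc E^k(U)\to\mc E^k(U'),
\]
compatible with the exchange of factors. The complex $i^*IC$ lies in even degrees $\le c-1$. For $k=1$ the first term therefore vanishes, so $\mc E^1(N)=0$. For $k=2$ it is the space of bilinear forms on the local system $\mc H^{c-1}(i^*IC)$. This local system is zero for even $c$ and has rank at most $1$ for odd $c$, so all these forms are symmetric. By induction, $\dagger$ has no eigenvalue $-1$ on $\mc E^2(N)$. This proves (i).

For (ii), consider the spectral sequence $H^p(BT)\otimes\mc E^q(N)\Rightarrow\mc E_T^{p+q}(N)$. Since $\mc E^1(N)=0$, the map $\mc E_T^2(N)\to\mc E^2(N)$ is surjective with kernel $H^2(BT)$. Consequently, the kernel of $\mc E^4_T(N)\to\mc E^4(N)$ is $H^2(BT)\cdot\mc E_T^2(N)$. By (i), the involution $\dagger$ is trivial on $\mc E_T^2(N)$, and hence on this kernel.

Let $\widetilde C\subset\mc E_T^2(N)$ be the preimage of $C$, and take $m,m'\in\widetilde C$. The commutator $[m,m']$ lies in the kernel above, so it is fixed by $\dagger$. On the other hand,
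\[
[m,m']^\dagger=[m'^\dagger,m^\dagger]=-[m,m'].
\]
Thus $[m,m']=0$. The space $IH^2_T(N)$ is an extension of $IH^2(N)$ by $H^2(BT)\cdot 1$, so $\widetilde C\cdot1=IH_T^2(N)$. Acting on the modules $IH_T^*(U_\tau)$, the space $\widetilde C$ gives a commuting lift for the fan of faces of $\sigma$. Theorem \ref{t:main} finishes the proof.
\end{proof}

\subsection{Two toric singularities}
Let $N_4$ be the affine cone over the Segre embedding of $(\PP^1)^3$. Let $N_8\subset(\C^2\otimes\C^2)^{4}$ be the set of quadruples
\[
(r_i\,y_i\otimes y_{i+1})_{i\in\Z/4},\qquad r_i\in\C,\quad y_i\in\C^2.
\]
The subscripts indicate the dimensions. The variety $N_8$ is the singularity that Kashiwara and Saito \cite{KS} used to produce a reducible characteristic variety. The variety $N_4$ appears in Braden's appendix to \cite{Wi} as a source of $2$-torsion.

\begin{lemma}\label{l:two}
The varieties $N_4$ and $N_8$ are thin affine toric varieties, and their cones have no small triangulations.
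\end{lemma}
\begin{proof}
The cone of $N_4$ is generated by vectors $u_i,u_i'$ for $i=1,2,3$, with relations $u_1+u_1'=u_2+u_2'=u_3+u_3'$. The only singular orbit has codimension $4$, so $N_4$ is thin. The interior point $u_1+u_1'$ has exactly three nonnegative expansions with linearly independent support, namely $u_i+u_i'$. Hence every triangulation has an interior face with $2=4/2$ elements.

Let $(\C^\times)^4$ act on the space $\C^{12}$ of all $(r_i,y_i)$, the $i$-th factor scaling $y_i$ with weight $1$ and $r_{i-1},r_i$ with weight $-1$. The invariants are generated by the entries of the tensors $r_i\,y_i\otimes y_{i+1}$, so $N_8$ is the affine quotient. It is therefore toric, and its cone is generated by vectors $u_i,u_i',p_i$ for $i\in\Z/4$, with relations $u_i+u_i'=p_{i-1}+p_i$.

The nonnegative expansions of $z=p_1+p_2+p_3+p_4$ are
\[
z=\sum_i\lambda_i(u_i+u_i')+\sum_i(1-\lambda_i-\lambda_{i+1})\,p_i,\qquad\lambda_i\ge0,\quad\lambda_i+\lambda_{i+1}\le1.
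\]
Taking all $\lambda_i$ small and positive shows that $z$ is an interior point. An expansion with linearly independent support corresponds to a vertex of this polytope of parameters. The $4$-cycle is bipartite, so the constraint matrix is totally unimodular and the vertices are integral. At a vertex, the coefficients are therefore $0$ or $1$, and their sum is $4$. Hence every triangulation has an interior face with $4=8/2$ elements.

Finally, $N_8$ is resolved by the total space of $\bigoplus_i\mc O(-1)_i\otimes\mc O(-1)_{i+1}$ over $(\PP^1)^4$. The fiber over a point is $(\PP^1)^k$, where $k$ counts the pairs of cyclically adjacent tensors that both vanish. The possible positive values are $k=1,2,4$, attained on loci of codimension $3,5,8$. So an orbit of odd codimension $c$ has $c-1\ge2k$. By the decomposition theorem, the stalk of $\mc H^{c-1}(IC)$ is a summand of $H^{c-1}((\PP^1)^k)$, which has dimension at most $1$.
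\end{proof}

\begin{lemma}\label{l:slice}
For $w$ as in Theorem \ref{t:schubert}, the variety $X_w$ has an open subset isomorphic to $\C^m\times N$ for some $m$, with $N=N_8$ in the first case and $N=N_4$ in the second.
\end{lemma}
\begin{proof}
Under the projection $X_w\to G/P_J$, the preimage of the cell of $w^J$ is open and isomorphic to $\C^{\ell(w^J)}\times X_{w_J}$. So we may assume that $G$ has type $D_4$ or $A_7$ and $w=w_J$.

In type $D_4$, let $P$ be the parabolic subgroup corresponding to $s_1,s_3,s_4$. Embed $G/P$ in $\PP(V(\omega_2))$, and let $v$ be the highest weight vector. The Schubert variety of $s_1s_3s_4s_2$ in $G/P$ is swept out by the line through $[v]$ and $[f_2v]$ under the subgroup $\mathrm{SL}_2^3\subset P$. This subgroup fixes $v$, and $f_2v$ is the highest weight vector of a copy of $\C^2\otimes\C^2\otimes\C^2$. So this Schubert variety is the projective cone over $(\PP^1)^3$. Its preimage in $G/B$ is $X_w$, which therefore contains $\C^3\times N_4$ as an open subset.

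In type $A_7$, let $y=21654387$. A neighborhood of $yB$ in $X_w$ is the product of an affine space and $X_w\cap B^-yB/B$, by \cite[Lemma A4]{KL}. The cell $B^-yB/B$ is parametrized by the matrices
\[
\begin{pmatrix}Q&0&0&0\\a&0&Q&0\\b&Q&0&0\\c&d&e&Q\end{pmatrix},\qquad Q=\begin{pmatrix}0&1\\1&0\end{pmatrix},
\]
with arbitrary $2\times2$ blocks $a,b,c,d,e$. Both $w$ and $w^{-1}$ have descents at $1,3,5,7$. Hence $X_w$ is defined by bounds $\varrho_{ij}$ on the ranks of the submatrices formed by the block rows $\ge i$ and the block columns $\le j$. Reading them off from $w$, we get
\[
(\varrho_{ij})_{i=2,3,4;\ j=1,2,3}=\begin{pmatrix}1&3&4\\1&2&3\\0&1&1\end{pmatrix}.
\]
These conditions are equivalent to
\[
c=0,\qquad\rk\begin{pmatrix}a\\b\end{pmatrix}\le1,\qquad\rk\begin{pmatrix}d&e\end{pmatrix}\le1,\qquad dQb=0,\qquad eQa=0.
\]
For a column vector $x=(x',x'')^t$ put $x^\perp=(x'',-x')$. The solutions are exactly
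\[
Qa=r_1\,y_2y_1^t,\qquad e=r_2\,y_3y_2^\perp,\qquad d=r_3\,y_3y_4^\perp,\qquad Qb=r_4\,y_4y_1^t.
\]
Indeed, choose nonzero vectors such that $y_1^t$ spans a line containing the rows of $a$ and $b$, the vector $y_3$ spans a line containing the columns of $d$ and $e$, and
\[
\operatorname{im}Qa\subset\C y_2\subset\ker e,\qquad\operatorname{im}Qb\subset\C y_4\subset\ker d.
\]
After a linear change of coordinates, this set of solutions is $N_8$.
\end{proof}

\subsection{Proof of Theorem \ref{t:schubert}}
Put $X=X_w$, and let $U=\C^m\times N$ be as in Lemma \ref{l:slice}. Restriction gives a homomorphism $\mc E^*(X)\to\mc E^*(U)=\mc E^*(N)$. The map $IH^2(X)\to IH^2(U)=IH^2(N)$ is surjective. Indeed, $IH^2(N)$ is pure of weight $2$, because $N$ is contracted to a point by a $\C^\times$-action, while the cokernel embeds into $IH^3_{X\setminus U}(X)$, which has weights $\ge3$.

By Proposition \ref{p:lift}(ii) and Lemma \ref{l:two}, we obtain:
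\begin{itemize}
\item[$(*)$] There is no subspace $C\subset\mc E^2(X)$ with $C\cdot1=IH^2(X)$ whose image in $\mc E^2(N)$ consists of pairwise commuting elements.
\end{itemize}
Part (ii) follows from $(*)$, Theorem \ref{t:ext} and Lemma \ref{l:cyclic}, applied with halved degrees.

For (i), suppose that $IH^*(X)$ is a graded associative $H^*(X)$-algebra. We may assume that its unit is $1$. Let $\langle\ ,\,\rangle$ be the Poincar\'e pairing, which is symmetric. The form $\langle uv,1\rangle$ equals $\langle\psi u,v\rangle$ for an $H^*(X)$-linear operator $\psi$ of degree $0$. By Theorem \ref{t:ext} this operator is a scalar, and taking $v=1$ shows that $\psi=1$.

For $a\in IH^2(X)$, let $l_a,r_a\in\mc E^2(X)$ be left and right multiplication by $a$. Then
\[
\langle au,v\rangle=\langle auv,1\rangle=\langle a,uv\rangle=\langle uv,a\rangle=\langle uva,1\rangle=\langle u,va\rangle,
\]
so $l_a^\dagger=r_a$. By Proposition \ref{p:lift}(i), the elements $l_a$ and $r_a$ have the same image in $\mc E^2(N)$. Associativity gives $[l_a,r_b]=0$, so the images of the $l_a$ commute. Since $l_a1=a$, this contradicts $(*)$.

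Finally, a classical Dynkin diagram of rank $n$ contains $k=\lfloor n/8\rfloor$ disjoint, pairwise nonadjacent subdiagrams $J_1,\dots,J_k$ of type $A_7$. Let $J$ be their union. For uniformly distributed $w$, the element $w_J=(w_{J_1},\dots,w_{J_k})$ is uniformly distributed in $S_8^k$. The probability that none of its components equals $62845173$ is $(1-1/8!)^k$. \qed

\begin{example}
For the projective cone $X$ over $Y=(\PP^1)^3$ the obstruction can be seen by hand. Here $IH^2(X)=H^2(Y)$ has the standard basis $a,b,c$. Multiplication by $h=a+b+c$ identifies $IH^2(X)$ with $IH^4(X)=H^4(X)$ and with $IH^6(X)$. Compatibility with the action of $H^4(X)$ forces $uv=h(u*v)$ for $u,v\in IH^2(X)$, where $u*v$ is defined by the same equation in $H^4(Y)$. So $*$ would have to be associative. But $a*a=0$ and $a*b=(a+b-c)/2$, whence $a*(a*b)=(b-c)/2\ne0$.
\end{example}

\begin{remark}
We do not classify the Schubert varieties for which Problem \ref{problem} is solvable, and we do not know whether $S_8$ is the smallest symmetric group containing a counterexample. For toric varieties, we make no claim about the nonequivariant analogue of Theorem \ref{t:toric}.
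\end{remark}

\end{document}
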